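# Stabilization of a nonlinear water waves system by a single wave maker

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that one scalar input stabilizes the full nonlinear equations of two-dimensional gravity water waves, without viscosity or surface tension. The water lies in a flume ending in a sloping beach, on which the shoreline moves freely. A submerged wave maker imposes the normal velocity $v(t)h$, where $h$ is a fixed profile, and $v$ is given by a passive pressure feedback. Suppose that the beach angle is not of the form $\pi/(2n)$ and that $h$ satisfies explicit nondegeneracy conditions. Then every small compatible initial state gives rise to a unique global solution, which returns to rest faster than any power of time. In trapezoidal flumes the assumptions hold for all but countably many angles and for a generic profile. The proof rests on two facts. The corner at the shore couples the $k$-th sloshing mode to the wave maker with a strength bounded below by a power of $k$. Moreover, all losses of derivatives can be placed on the time variable, where a Nash–Moser iteration absorbs them.

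## 1. Notation

We identify $\mathbb R^2$ with $\mathbb C$. For vectors, the subscripts $1,2$ denote components. We write $e_2=(0,1)$, and $\mathbf n$ is the outer unit normal.

The water at rest fills a bounded, simply connected Lipschitz domain $\Omega\subset\{y<0\}$. Near the surface there is a vertical wall on the left and a straight beach of angle $\omega\in(0,\pi/2)$ on the right: for some small $d>0$,
$$\Omega\cap\{y>-4d\}=\{-4d<y<0,\ \ 0<x<\pi+y\cot\omega\}.$$
The bottom is otherwise arbitrary. The top side $S$ is identified with $(0,\pi)$, and the rest of $\partial\Omega$ is the wall $\Gamma_w$. We set
$$\mu=\frac{\pi}{2\omega}>1,\qquad \Omega'=\Omega\cap\{y>-2d\}.$$
Polar coordinates at the shore are defined by $\pi-x+iy=re^{i(\theta-\omega)}$. Thus $\theta=0$ on the beach and $\theta=\omega$ on $S$.

Sobolev regularity on or near $S$ always refers to the extension by reflection in $x=0$. Potentials, pressures and vertical components are extended evenly, horizontal components and stream functions oddly. Fix $p>2$ with $3-2/p<\pi/\omega$. For $j=1,2$ we use the following spaces:

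- $Y_j$, the even functions in $W^{j-1/p,p}(S)$, and $\mathcal Q_j=(Y_j/\mathbb R)\times\mathbb R$;
- $Z_j$, the vector fields in $W^{j-1/p,p}(S)$ whose value at $\pi$ is tangent to the beach;
- $\mathcal W_j$, the vector fields in $L^2(\Omega)$ which belong to $W^{j,p}(\Omega')$.

Recall that $W^{1,p}(\Omega')$ and $W^{1-1/p,p}(S)$ are algebras of continuous functions. They act by multiplication on $H^1(\Omega')$ and $H^{1/2}(S)$, respectively. The space $V=H^1(\Omega)/\mathbb R$ has the inner product $(\phi,\chi)_V=\int_\Omega\nabla\phi\cdot\nabla\chi$. A class modulo constants is represented, when necessary, by its element with zero mean on $S$.

For a Banach space $B$ and $\sigma\ge0$, let $\mathcal E^\sigma(B)$ consist of those $f\in C^\infty([0,\infty);B)$ for which all the norms
$$\|f\|_{n,\sigma}=\max_{j\le n}\ \sup_{t\ge0}\ (1+t)^\sigma\|\partial_t^jf(t)\|_B$$
are finite. The subspace $\mathcal E_0^\sigma(B)$ consists of the functions that vanish to infinite order at $0$. They are extended by zero to $t<0$. We use the standard inequalities
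$$\begin{gathered}\|f\|_{j,\sigma}\le C_n\|f\|_{0,\sigma}^{1-j/n}\|f\|_{n,\sigma}^{j/n},\qquad \|F(f)\|_{n,0}\le C_n(1+\|f\|_{n,0}),\\ \|fg\|_{n,\sigma+\sigma'}\le C_n\big(\|f\|_{n,\sigma}\|g\|_{0,\sigma'}+\|f\|_{0,\sigma}\|g\|_{n,\sigma'}\big),\end{gathered}\tag{1.1}$$
where $F$ and its derivatives are bounded on a ball containing the range of $f$.

## 2. The water wave model and its solutions

The control of linear water waves from the wall of a tank goes back to Reid and Russell [21] and Mottelet [19]. Su, Tucsnak and Weiss [23] showed that, in a rectangle, a wave maker with one scalar input and collocated feedback makes smooth linear waves decay polynomially. Our subject is the corresponding question for the nonlinear equations.

The fluid is incompressible, inviscid and irrotational, with density and gravity equal to one. As in [23], the wave maker injects and extracts fluid. It occupies a straight segment $\Gamma_0\subset\Gamma_w\cap\{y<-4d\}$, which may be arbitrarily short. Its *profile* is a real function $h\in L^2(\Gamma_0)$ with zero mean, extended by zero to the wall. We write $\langle h,\chi\rangle=\int_{\Gamma_0}h\chi$.

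Let $z(t,\alpha)$, $\alpha\in[0,\pi]$, be the positions of the surface particles. The fluid domain $\Omega(t)$ lies between this curve and the wall, whose straight parts continue above $y=0$. With $\Phi$ the velocity potential and $P_f=-\Phi_t-\frac12|\nabla\Phi|^2-y$ the fluid pressure, the equations are
$$\left\{\begin{aligned}&\Delta\Phi=0\ \text{ in }\Omega(t),&&\partial_{\mathbf n}\Phi=v(t)h\ \text{ on the wall},\\&z_t=\nabla\Phi(t,z),&&P_f(t,z)=P(t,z_1).\end{aligned}\right.\tag{2.1}$$
The control is the scalar $v$. (The input of [23] is $\dot v$.) We close the loop by
$$v=\Big\langle h,\ P_f+y+\tfrac12|\nabla\Phi|^2\Big\rangle+v_e=-\frac{d}{dt}\langle h,\Phi\rangle+v_e.\tag{2.2}$$
The atmospheric pressure $P(t,x)$ and the external input $v_e(t)$ are given disturbances, and may be zero. When they vanish,
$$\frac d{dt}\int_{\Omega(t)}\Big(\tfrac12|\nabla\Phi|^2+y\Big)=-v^2,$$
so the wave maker acts as a dashpot. Absorbers driven by a measurement at the wave maker are classical in hydrodynamics, see Milgram [17] and Clément [5].

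We now pass to a fixed domain. Write $z=(\alpha,0)+w$. Lemma 4.1 extends $w$ to a field $Ew$ that is tangent to the wall and vanishes for $y\le-d$. For $w$ in a small ball $\mathcal O\subset Z_2$ centred at $0$, the map $X=X_w=\mathrm{id}+Ew$ is a $C^1$ diffeomorphism from $\Omega$ onto the fluid domain $\Omega_w$. Put $U=\nabla\Phi\circ X$. Since $X=\mathrm{id}$ below depth $d$, we have $\langle h,\Phi\rangle=\ell(U)$ for a bounded functional $\ell$ on $L^2(\Omega)^2$ that does not depend on $w$.

**Definition 2.1.** A *solution* of (2.1)–(2.2) on $[0,T)$ is a triple $(w,U,v)\in C^\infty([0,T);\mathcal O\times\mathcal W_2\times\mathbb R)$ such that
$$\left\{\begin{aligned}&d\overline U\wedge dX=0\ \text{ in }\Omega,\qquad U\cdot\mathbf n=vh\ \text{ on }\Gamma_w,\qquad w_t=U\ \text{ on }S,\\&\big(z_{tt}+e_2+\nabla P(t,z_1)\big)\cdot z_\alpha=0,\qquad v+\ell(U_t)=v_e.\end{aligned}\right.\tag{2.3}$$

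**Remark 2.2.** The first equation says that $\overline U\circ X^{-1}$ is holomorphic, so $U\circ X^{-1}$ is the gradient of a harmonic function $\Phi$. This velocity field is $C^1$ up to the surface, shoreline included, and there $\nabla P_f=-z_{tt}-e_2$. Hence the fourth equation says that $P_f-P$ is constant along the surface. The constant is removed by adding a function of time to $\Phi$.

**Definition 2.3.** The *data* are an initial state $(w^{(0)},U^{(0)},v^{(0)})\in\mathcal O\times\mathcal W_2\times\mathbb R$ with $|\Omega_{w^{(0)}}|=|\Omega|$, and smooth functions $P,v_e$, with $P$ even in $x$. They are *compatible* if (2.3) has a formal power series solution $\sum_{j\ge0}(w^{(j)},U^{(j)},v^{(j)})t^j/j!$ with coefficients in $Z_2\times\mathcal W_2\times\mathbb R$. Given a weight $\rho$, their size of order $n$ is
$$\varepsilon_n=\sum_{j\le n}\|(w^{(j)},U^{(j)},v^{(j)})\|+\|v_e\|_{n,\rho}+\max_{i+j\le n}\ \sup_{t,x}\,(1+t)^\rho|\partial_t^i\partial_x^jP|.$$

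**Remark 2.4.** The formal solution is unique. Indeed, suppose that two of them agree up to order $j-1$. Then their coefficients $w^{(j)}$ agree. The differences of $U^{(j)}$ and of $v^{(j)}$ have the form $\nabla\Phi'\circ X$ and $v'$, where $\Phi'$ is harmonic and $\partial_{\mathbf n}\Phi'=v'h$ on the wall. By the last two equations in (2.3), $\Phi'$ is constant on the surface and $\langle h,\Phi'\rangle=0$. Green's formula gives $\nabla\Phi'=0$, and then $v'=0$ if $h\ne0$.

**Remark 2.5.** Compatibility is necessary for a solution to exist on any time interval. It holds automatically if the water starts from rest and the disturbances vanish near $t=0$. Also, the initial state of any smooth open-loop motion, for instance with $v=0$, is compatible if the feedback is switched on gradually. It suffices to take a compactly supported $v_e$ that equals $v+\ell(U_t)$ near $t=0$.

## 3. Statement of the main result

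A *sloshing mode* is a nonzero $\varphi\in H^1(\Omega)$ such that, for some $\lambda>0$,
$$(\varphi,\chi)_V=\lambda\int_S\varphi\chi\qquad\forall\,\chi\in H^1(\Omega).$$
Let $\lambda_1\le\lambda_2\le\dots$ be the eigenvalues and let $\varphi_k$ be corresponding modes, orthonormal in $L^2(S)$.

Let $H^1_{top}$ be the space of functions in $H^1(\Omega)$ that vanish on $S$. Following [23], define $Nh\in H^1_{top}$ by $(Nh,\chi)_V=\langle h,\chi\rangle$ for all $\chi\in H^1_{top}$. Separation of variables near the shore gives
$$Nh=\gamma(h)\,r^\mu\cos\mu\theta+\sum_{j=3,5,\dots}\gamma_j\,r^{j\mu}\cos j\mu\theta.\tag{3.1}$$

**Definition 3.1.** A profile $h$ is *strategic* if $\langle h,\varphi\rangle\ne0$ for every sloshing mode $\varphi$. It is *nondegenerate* if it is strategic and $\gamma(h)\ne0$.

The first notion is that of [23]. Without it, the linearized closed-loop system has an undamped mode.

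**Theorem 3.2.** *Assume that $\pi/(2\omega)$ is not an integer and that $h$ is nondegenerate. For every integer $\rho\ge2$ there exist $n_0\in\mathbb N$ and $\varepsilon_*,C>0$ such that the following holds for all compatible data with $\varepsilon_{n_0}\le\varepsilon_*$ and with every $\varepsilon_n$ finite.*

1. *The closed-loop system (2.1)–(2.2) has a solution on $[0,\infty)$ with these data. Any solution on an interval $[0,T)$ with the same data coincides with it.*

2. *The surface elevation $w_2$, the velocity $U$ and the control $v$ satisfy*
$$\|\partial_t^jw_2(t)\|_{Y_2}+\|\partial_t^jU(t)\|_{\mathcal W_2}+|\partial_t^jv(t)|\le\frac{C\varepsilon_{n_0}}{(1+t)^\rho}\qquad(t\ge0,\ \ 0\le j\le\rho).\tag{3.2}$$

3. *If $P$ and $v_e$ vanish for large $t$, then for every $j$ the left side of (3.2) decays faster than any power of $t$.*

The assumptions are generic, in the following sense.

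**Proposition 3.3.**

1. *If the eigenvalues $\lambda_k$ are simple, then for every choice of $\Gamma_0$ the nondegenerate profiles form the complement of a countable union of closed hyperplanes. In particular they are a dense $G_\delta$ set in the space of profiles.*

2. *For the trapezoids $\{-1<y<0,\ 0<x<\pi+y\cot\omega\}$ with $0<\cot\omega<\pi$, the eigenvalues are simple for all but countably many $\omega$.*

**Remark 3.4.** The closest nonlinear stabilization results known to us are those of Alazard [1, 2] and of Ding and Zhao [6]. Their control is a pressure distributed over part of the surface, so the input is infinite-dimensional. Their decay estimates hold as long as the solution is assumed to exist and to obey uniform bounds. Alazard, Marzuola and Wang [3] treat a linear model with such damping. For a moving shoreline, de Poyferré [7] proved a priori estimates at small angles, and Ming and Wang [18] proved local existence with surface tension. We know of no earlier theorem giving global existence and decay for nonlinear gravity waves in a tank with finitely many inputs.

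**Remark 3.5.** The beach in our model dissipates no energy. Its role is to make short waves visible at depth, see Proposition 5.2. In a rectangle, $\langle h,\varphi_k\rangle$ is exponentially small for every submerged profile. Our method does not apply there, and we make no claim for the angles $\pi/(2n)$.

**Remark 3.6.** Several tools are borrowed. The model solution in Section 5 is due to Peters [20]. Its use in quasimodes follows Levitin, Parnovski, Polterovich and Sher [15]. The change of unknowns in Lemma 6.2 is a form of the one used by Beale, Hou and Lowengrub [4] and by Lannes [13]. High regularity in time with limited regularity at corners appears, for linear waves, in Lannes and Ming [14]. Nash–Moser schemes were used for free surfaces in [13, 16], and with decay weights by Klainerman [12]. For approximate inverses with quadratic error see Hamilton [9].

## 4. Some background on Neumann maps in a domain with a beach

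This section contains the elliptic theory that we need. Its regularity indices stay fixed in the rest of the paper.

**Lemma 4.1.** *There is a linear map $E$, bounded from $Z_j$ to $\mathcal W_j$ for $j=1,2$, such that $Ew=w$ on $S$, $Ew$ is tangent to the wall, and $Ew=0$ for $y\le-d$.*

*Proof.* The diffeomorphism
$$(x,y)\mapsto\big(x(1+y\pi^{-1}\cot\omega),\,y\big)\tag{4.1}$$
maps a rectangle onto $\Omega'$ and fixes $S$. Transporting vector fields by it reduces the problem to the rectangle, with $w_1(\pm\pi)=0$. Extend $w_1$ periodically, and extend $w_2$ to an even, compactly supported function. Both operations preserve $W^{j-1/p,p}$. Take the Poisson extensions to $y<0$ and multiply them by a cutoff in $y$. ∎

We use the following case of the regularity theory in polygons, see Grisvard [8, Sections 4.4 and 5.1].

**(R)** *Let $(j,s)$ be $(1,2)$, $(1,p)$ or $(2,p)$. Let $\phi\in H^1(\Omega)$ be a variational solution of a Neumann problem or of a homogeneous Dirichlet problem. Suppose that, in $\{y>-3d\}$, we have $\Delta\phi\in W^{j-1,s}$ and the Neumann data are in $W^{j-1/s,s}$ on each side. Then $\phi\in W^{j+1,s}(\Omega')$, with norm controlled by these data and by $\|\phi\|_{H^1}$.*

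After reflection, the only corners concerned have angle $\omega$. No singular terms or compatibility conditions occur, because the first singular exponent $\pi/\omega$ exceeds $j+1-2/s$.

Put $A_w=\det(\nabla X_w)\,(\nabla X_w)^{-1}(\nabla X_w)^{-T}$.

**Proposition 4.2.** *If $\mathcal O$ is small enough, the following holds for $w\in\mathcal O$.*

1. *For $j=1,2$ and $(g,v)\in\mathcal Q_j$ there is a unique $U=\mathcal U(w)(g,v)\in\mathcal W_j$ such that*
$$d\overline U\wedge dX_w=0,\qquad U\cdot\mathbf n=vh\ \text{ on }\Gamma_w,\qquad U_2=g\ \text{ on $S$ modulo constants}.$$

2. *For $(g,v)\in\mathcal Q_2$, the derivative $\tilde w\mapsto U'=\mathcal U'(w)[\tilde w](g,v)$ extends to a bounded map from $Z_1$ to $\mathcal W_1$. The field $U'$ is the unique solution of $d\overline{U'}\wedge dX_w+d\overline U\wedge dE\tilde w=0$ with the homogeneous boundary conditions.*

3. *For $s\in\{2,p\}$, $v\in\mathbb R$ and $g\in W^{1-1/s,s}(S)$ with zero mean, the solution $\phi\in V$ of*
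$$\int_\Omega A_w\nabla\phi\cdot\nabla\chi=\int_Sg\chi+v\langle h,\chi\rangle\qquad\forall\,\chi\in H^1(\Omega)$$
*belongs to $W^{2,s}(\Omega')$.*

*These solution operators are bounded. They are smooth functions of $w\in\mathcal O$, with each derivative bounded.*

*Proof.* Let $f\in W^{j-1,p}$ be supported in $\{y\ge-d\}$. Consider the equation $\operatorname{curl}U+i\operatorname{div}U=f$ with the boundary conditions in 1. We solve it by $U=\nabla\phi+\nabla^\perp\psi$, where $\psi$ solves a homogeneous Dirichlet problem and $\phi$ a Neumann problem. The free constant on $S$ is fixed by the solvability condition of the latter. The solution $\mathcal T(f,g,v)$ is unique because $\Omega$ is simply connected, and it lies in $\mathcal W_j$ by (R).

Define $\mathcal B(w,U)$ by $\mathcal B(w,U)\,dx\wedge dy=-d\overline U\wedge dEw$. The problem in 1 is then
$$U=\mathcal T(\mathcal B(w,U),g,v).$$
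The bilinear map $\mathcal B$ is bounded from $Z_2\times\mathcal W_j$ to $W^{j-1,p}$. A Neumann series therefore gives 1, with analytic dependence on $w$. The derivative solves
$$U'=\mathcal T\big(\mathcal B(w,U')+\mathcal B(\tilde w,U),0,0\big).$$
Since $\mathcal B$ is also bounded from $Z_1\times\mathcal W_2$ to $L^p$, we obtain 2.

For 3, move $(A_w-I)\nabla\phi$ to the right side. The matrix $A_w-I$ is small in $W^{1,p}$ and supported in $\{y\ge-d\}$. If $\phi\in W^{2,s}(\Omega')$, this term gives a source in $L^s$ and Neumann data in $W^{1-1/s,s}$. By (R), the resulting Neumann series converges in $V\cap W^{2,s}(\Omega')$. ∎

## 5. Sloshing modes and the system linearized at rest

From here until the end of the proof of Theorem 3.2, its assumptions on $\omega$ and $h$ are in force. For our class of domains, [15, Proposition 1.3] gives
$$\lambda_k=k+\frac{1-\mu}{4}+o(1).\tag{5.1}$$

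The next lemma describes Peters' wave on an infinite beach. An upper bound for its remainder is given in [15, Theorem 2.1]. We need the exact leading term, so we include the construction.

**Lemma 5.1.** *In the sector $0<\theta<\omega$ there is a harmonic function*
$$\psi=c_0e^y\cos(\pi-x-\vartheta)+R(r,\theta),$$
*with real constants $c_0,\vartheta$, that is $H^1$ near the vertex and smooth elsewhere on the closed sector. It satisfies $\partial_{\mathbf n}\psi=0$ for $\theta=0$ and $\psi_y=\psi$ for $\theta=\omega$. As $\lambda\to\infty$,*
$$\lambda^\mu R(\lambda r,\theta)\longrightarrow\frac{r^{-\mu}\cos\mu\theta}{\Gamma(1-\mu)}\tag{5.2}$$
*in $C^1$ on compact subsets of $\{r>0,\ 0\le\theta\le\omega\}$.*

*Proof.* For $|\operatorname{Im}s|<\pi/2$ define $K$ by
$$\log K(s)=-\frac1{2\pi}\int_{\mathbb R}\frac{\log(1+e^{-2\mu\tau})}{\cosh(s-\tau)}\,d\tau.$$
The numerator is holomorphic for $|\operatorname{Im}\tau|<\omega$. By moving the line of integration, $\log K$ extends holomorphically to $|\operatorname{Im}s|<\pi/2+\omega$, and it is $O(e^{-\operatorname{Re}s/2})$ in every narrower strip. The residue theorem gives
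$$K(s+i\pi/2)\,K(s-i\pi/2)=(1+e^{-2\mu s})^{-1}.\tag{5.3}$$
This continues $K$ meromorphically to $\mathbb C$, with all zeros and poles on the imaginary axis. For $|\operatorname{Im}s|\le(\pi+3\omega)/2$ there are no zeros, and the only poles are simple ones at $\pm i(\pi/2+\omega)$.

The definition also gives $K(\bar s)=\overline{K(s)}$ and $K(s)=e^{\mu s}K(-s)$. Hence $I(\zeta)=K(\log\zeta)$ satisfies, for bounded $\arg\zeta$,
$$I(\zeta)=1+O(|\zeta|^{-1/2})\quad(\zeta\to\infty),\qquad I(\zeta)\sim\zeta^\mu\quad(\zeta\to0).\tag{5.4}$$

Consider
$$H(s)=\frac{(e^s-i)K(s+i\omega)}{(e^s+i)K(s-i\omega)}.$$
It has no zeros or poles for $|\operatorname{Im}s|\le\pi/2$. The right side of (5.3) has period $2i\omega$, so $H(s+i\pi)H(s)=1$. Thus $H$ is entire and $2\pi i$-periodic. By (5.4) it tends to $1$ as $\operatorname{Re}s\to\pm\infty$, so $H\equiv1$. This means that
$$(\zeta+i)I(\zeta e^{-i\omega})\ \text{ is real for }\zeta>0.\tag{5.5}$$

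For $Z=re^{i\theta}$ set $\psi=\operatorname{Re}F$, where
$$F=\frac1{2\pi i}\int I(\zeta)\,e^{Z\zeta}\,\frac{d\zeta}\zeta.$$
The contour arrives from infinity along $\arg\zeta=-(\pi+3\omega)/2$, follows $|\zeta|=2$, and leaves along $\arg\zeta=(\pi+\omega)/2$. The exponential decays on both rays, uniformly for $0\le\theta\le\omega$.

For $\theta=0$ we may rotate one ray to make the contour symmetric about the real axis. So $F$ is real there, which gives the Neumann condition. For $\theta=\omega$, replace $\zeta$ by $\zeta e^{-i\omega}$ and symmetrize again. Then (5.5) shows that $\partial_rF+iF$ is real, which gives $\psi_y=\psi$. Moreover,
$$F'(Z)=\frac1{2\pi i}\int(I(\zeta)-1)e^{Z\zeta}\,d\zeta=O(r^{-1/2})\qquad(r\to0),$$
so $\psi$ is $H^1$ near the vertex.

Now shrink the circle to the origin. Only the pole $e^{-i(\pi/2+\omega)}$ is crossed, and its residue is a multiple of $e^{y-i(\pi-x)}$. Let $R$ be the real part of the remaining integral over the two rays. By (5.4), dominated convergence and Hankel's formula,
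$$\frac1{2\pi i}\int\lambda^\mu I(\zeta/\lambda)\,e^{Z\zeta}\,\frac{d\zeta}\zeta\ \longrightarrow\ \frac1{2\pi i}\int\zeta^{\mu-1}e^{Z\zeta}\,d\zeta=\frac{Z^{-\mu}}{\Gamma(1-\mu)},$$
and likewise for the derivative in $Z$. This is (5.2). ∎

The limit in (5.2) is nonzero exactly when $\mu\notin\mathbb N$. This is the only reason for our assumption on the angle.

**Proposition 5.2.** *The numbers $b_k=\langle h,\varphi_k\rangle$ satisfy $|b_k|\ge ck^{-\mu}$ for some $c>0$ and all $k$.*

*Proof.* We first show that
$$\sum_k\lambda_kb_k^2<\infty.\tag{5.6}$$
By (3.1) and $\mu>1$, the function $Nh$ is $H^2$ near $S$. So $\partial_yNh|_S$ is the trace of some $\chi_0\in H^1(\Omega)$. Since $(Nh,\varphi_k)_V=0$, Green's formula gives $b_k=-\int_S\chi_0\varphi_k=-\lambda_k^{-1}(\chi_0,\varphi_k)_V$. The functions $\lambda_k^{-1/2}\varphi_k$ are orthonormal in $V$, so Bessel's inequality gives (5.6).

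Let $\beta(r)$ be a smooth cutoff, equal to $1$ near $0$ and supported in $r<d$. Let $\kappa=\Delta(\beta r^{-\mu}\cos\mu\theta)$, computed for $r>0$. This smooth function vanishes near the vertex. Green's formula on $\{r>\epsilon\}$, with $\epsilon\to0$, and (3.1) give
$$\int_\Omega\kappa\,Nh=2\mu\,\gamma(h)\int_0^\omega\cos^2\mu\theta\,d\theta=\frac\pi2\gamma(h).\tag{5.7}$$

For large $\lambda\in\vartheta/\pi+\mathbb N$ define the quasimode
$$\psi_\lambda=c_0e^{\lambda y}\cos(\lambda(\pi-x)-\vartheta)+\beta(r)R(\lambda r,\theta).$$
It is bounded in $L^2(S)$ and satisfies $\partial_y\psi_\lambda=\lambda\psi_\lambda$ on $S$. Its normal derivative on the wall vanishes near both ends of $S$ and is exponentially small elsewhere. The number $\langle h,\psi_\lambda\rangle$ is also exponentially small. By (5.2),
$$(\psi_\lambda,\chi)_V-\lambda\int_S\psi_\lambda\chi=\lambda^{-\mu}L_\lambda(\chi),\qquad L_\lambda\to-\frac{\kappa}{\Gamma(1-\mu)}\ \text{ in }H^1(\Omega)'.\tag{5.8}$$

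In $V$ we have the orthogonal expansion $\psi_\lambda=\psi^{top}+\sum_{k\ge1}c_k\varphi_k$, where $\psi^{top}\in H^1_{top}$ and $c_k=\int_S\psi_\lambda\varphi_k$. Testing (5.8) with $Nh$ gives
$$\langle h,\psi^{top}\rangle=(Nh,\psi_\lambda)_V=\lambda^{-\mu}L_\lambda(Nh).$$
Applying $h$ to the expansion and using (5.7), we obtain
$$\lambda^\mu\sum_kc_kb_k\ \longrightarrow\ \frac{\pi\gamma(h)}{2\Gamma(1-\mu)}\ne0.\tag{5.9}$$

Testing (5.8) with $\varphi_k$ gives $(\lambda_k-\lambda)\lambda^\mu c_k=L_\lambda(\varphi_k)$. The sum $\sum_k|L_\lambda(\varphi_k)|^2/\lambda_k$ is bounded uniformly in $\lambda$. Hence the terms of (5.9) with $|\lambda_k-\lambda|\ge1/4$ contribute at most
$$C\Bigg(\sum_{|\lambda_k-\lambda|\ge1/4}\frac{\lambda_kb_k^2}{(\lambda_k-\lambda)^2}\Bigg)^{1/2},$$
which tends to zero by (5.6) and dominated convergence.

So for each large $\lambda$ in our sequence some $\lambda_k$ lies within $1/4$ of $\lambda$. By (5.1) this $k$ is unique, and consecutive values of $\lambda$ give consecutive indices. Thus every large $k$ occurs. Since $c_k$ is bounded, (5.9) proves the estimate for large $k$. The remaining $b_k$ are nonzero because $h$ is strategic. ∎

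**Proposition 5.3.** *For every integer $\sigma\ge0$ there is an $m$ with the following property. Let $(\phi,\xi)\in\mathcal E^0_0(V\times L^2(S))$, with $\int_S\xi=0$, and let $v$ be such that*
$$\begin{gathered}(\phi,\chi)_V=\int_S\xi_t\chi+v\langle h,\chi\rangle+\langle f_0,\chi\rangle\qquad\forall\,\chi\in V,\\ \phi_t+\xi=f_1\ \text{ on $S$ modulo constants},\qquad v+\langle h,\phi_t\rangle=f_2,\end{gathered}$$
*where $f=(f_0,f_1,f_2)\in\mathcal E_0^\sigma(V'\times L^2(S)/\mathbb R\times\mathbb R)$. Then $\|(\phi,\xi)\|_{n,\sigma}\le C_n\|f\|_{n+m,\sigma}$ for all $n$.*

*Proof.* Eliminating $\xi$ and $v$ gives $\mathcal L(\partial_t)\phi=f_0+\partial_tf_1+f_2h$, where $\mathcal L(s):V\to V'$ is defined on the complexified spaces by
$$\langle\mathcal L(s)\phi,\chi\rangle=\int_\Omega\nabla\phi\cdot\nabla\chi+s^2\int_S\phi\chi+s\langle h,\phi\rangle\langle h,\chi\rangle.$$
Suppose that $\mathcal L(i\tau)\phi=g$ with $\tau\in\mathbb R$. Testing with $\bar\phi$ and taking the imaginary part gives
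$$|\tau|\,|\langle h,\phi\rangle|^2\le\|g\|\,\|\phi\|.\tag{5.10}$$
Since $h$ is strategic, $\mathcal L(i\tau)$ is injective. It is a compact perturbation of the isomorphism $\mathcal L(0)$, hence invertible.

For large $|\tau|$, let $\lambda_k$ be an eigenvalue nearest to $\tau^2$, and write $\phi=c\varphi_k+\phi'$ with $\phi'\perp\varphi_k$. The first two terms of $\mathcal L(i\tau)$ act as $1$ on $H^1_{top}$ and as $1-\tau^2/\lambda_j$ on $\varphi_j$. By (5.1),
$$\|\phi'\|\le C\tau^2\big(\|g\|+|\tau|\,|\langle h,\phi\rangle|\big).$$
Also $|cb_k|\le|\langle h,\phi\rangle|+C\|\phi'\|$ and $\|\varphi_k\|_V\le C|\tau|$. Proposition 5.2 gives
$$\|\phi\|\le C|\tau|^{2\mu+4}\big(\|g\|+|\langle h,\phi\rangle|\big).$$
Together with (5.10), and by continuity for bounded $\tau$, this yields
$$\|\mathcal L(i\tau)^{-1}\|\le C(1+|\tau|)^{4\mu+8}.$$

Every $\tau$-derivative of $\mathcal L(i\tau)^{-1}$ is therefore polynomially bounded too. For $m'$ large, $(1+i\tau)^{-m'}\mathcal L(i\tau)^{-1}$ is the Fourier transform of a kernel $\mathcal G(t)=O((1+|t|)^{-\sigma-2})$. The identity
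$$\phi=\mathcal G*(1+\partial_t)^{m'}\mathcal L(\partial_t)\phi$$
holds for compactly supported smooth $\phi$, and by truncation for $\phi\in\mathcal E_0^0(V)$. It gives the estimate for $\phi$. The estimate for $\xi=f_1-\phi_t$ follows. ∎

## 6. The system linearized around a small motion

In this section we solve the first three equations of (2.3) exactly. We then construct an approximate inverse for the linearization of the last two.

Write $\|\cdot\|_n=\|\cdot\|_{n,\rho}$ and $|\cdot|_n=\|\cdot\|_{n,0}$. The unknown is $q=(\eta,v)\in\mathcal E^\rho(\mathcal Q_2)$, with $\eta(0)=w_2^{(0)}$ modulo constants. We assume that
$$\|q\|_m+\varepsilon_m\le\delta.\tag{6.1}$$
Here $m$ and $\delta$ depend only on $\Omega,h,\rho$. We increase $m$ and decrease $\delta$ finitely many times. Constants $C_n$ may depend on a bound for $\varepsilon_{n+m}$, but not on $q$.

A linear map $f\mapsto F$, depending on $q$, is called *tame* if
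$$\|F\|_n\le C_n\big(\|f\|_{n+m}+\|q\|_{n+m}\|f\|_m\big)\qquad\forall\,n,$$
with $|\cdot|$ in place of $\|\cdot\|$ for functions in $\mathcal E^0$. A function $B$ is a *coefficient* if $|B|_n\le C_n(1+\|q\|_{n+m})$ for all $n$. It is a *decaying coefficient* if $\|B\|_n$ obeys this bound.

Compositions of tame maps are tame. By (1.1), multiplication by a coefficient is tame, and multiplication by a decaying coefficient is tame from $\mathcal E^0$ to $\mathcal E^\rho$. We also need the following fact.

**(O)** *If $B$ is a decaying operator-valued coefficient and $x_t=Bx+f$, $x(0)=0$, then $f\mapsto(x,x_t)$ is tame from $\mathcal E_0^\rho$ to $\mathcal E_0^0\times\mathcal E_0^\rho$.*

Indeed, Gronwall's lemma gives $|x|_0\le C\|f\|_0$. The rest follows by induction from $|x|_n\le|x|_0+\|x_t\|_{n-1}$ and
$$\|x_t\|_n\le\|f\|_n+C_n\big(\|B\|_n|x|_0+\|B\|_0|x|_n\big).$$

Given $q$, define $w$ and $U$ by the following differential equation in $Z_2$:
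$$w_t=U|_S,\qquad U=\mathcal U(w)(\eta_t,v),\qquad w(0)=w^{(0)}.\tag{6.2}$$
Since $\|w_t(t)\|\le C\delta(1+t)^{-2}$, the solution is global, stays in $\mathcal O$ and has a limit $w_\infty$. The same induction gives
$$\|w_t\|_n+\|U\|_n\le C_n\|q\|_{n+1}.\tag{6.3}$$
We have $w_2=\eta$ modulo constants. The area of $\Omega_{w(t)}$ is conserved because $h$ has zero mean. So $w_2(t)$ vanishes somewhere, and
$$\|w_2(t)\|_{Y_2}\le C\|\eta(t)\|_{Y_2/\mathbb R}.\tag{6.4}$$
In particular $\Omega_{w_\infty}=\Omega$. The limit $w_\infty$ need not be zero, because the particles drift.

Let $\partial_\alpha^{-1}$ denote the primitive modulo constants. The last two equations in (2.3) read $\mathcal F(q)=0$, where
$$\mathcal F(q)=\big(\Pi,\ v+\ell(U_t)-v_e\big),\qquad\Pi=\eta+P(t,z_1)+\partial_\alpha^{-1}(z_{tt}\cdot z_\alpha).$$
This map takes values in $\mathcal E^\rho(\mathcal Q_2)$. Let $r\in\mathcal E_0^\rho(\mathcal Q_2)$ be such that $q+r$ also satisfies (6.1). Then
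$$\|\mathcal F(q)\|_n\le C_n(\|q\|_{n+m}+\varepsilon_{n+m}),\qquad\|\mathcal F'(q)r\|_0\le C\|r\|_m,\tag{6.5}$$
$$\|\mathcal F(q+r)-\mathcal F(q)-\mathcal F'(q)r\|_n\le C'_n\|r\|_{n+m}^2,\tag{6.6}$$
where $C_n'$ may also depend on a bound for $\|q\|_{n+m}+\|r\|_{n+m}$. The first estimate follows from (6.3) and (1.1). For the others, differentiate (6.2) once and twice along the segment from $q$ to $q+r$. This gives equations of type (O) whose sources are respectively linear and quadratic in $r$. Every term, there and in the derivatives of $\mathcal F$, contains a factor in $\mathcal E^\rho$.

We now introduce
$$A=A_w,\qquad\nu=(-\partial_\alpha z_2,\partial_\alpha z_1),\qquad G=z_{tt}+e_2+\nabla P(t,z_1),\qquad a=\frac{G\cdot\nu}{|z_\alpha|^2},$$
and, in $\Omega'$, the velocity gradient $M=\nabla U(\nabla X)^{-1}$. These are coefficients with values in $W^{1,p}$ or $W^{1-1/p,p}$. The coefficients $M$, $G-e_2$, $A_t$ and $a_t$ are decaying. The matrix $M$ is symmetric and traceless, $A$ is close to $I$, and $a$ is close to $1$.

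The linearization will be reduced to the system
$$\left\{\begin{aligned}&\int_\Omega A\nabla\phi\cdot\nabla\chi=\int_S\xi_t\chi+\tilde v\langle h,\chi\rangle+\langle f_0,\chi\rangle\qquad\forall\,\chi\in H^1(\Omega),\\&\phi_t+a\xi=f_1\ \text{ on $S$ modulo constants},\qquad\tilde v+\langle h,\phi_t\rangle=f_2.\end{aligned}\right.\tag{6.7}$$
The term $f_0\in V'$ is needed only for the third assertion of Theorem 3.2.

**Proposition 6.1.** *Let $f_0=0$ and $f=(f_1,f_2)\in\mathcal E_0^\rho(\mathcal Q_1)$. Then (6.7) has a solution with $(\nabla\phi,\xi,\tilde v)\in\mathcal E_0^\rho(\mathcal W_1\times Y_1\times\mathbb R)$, which depends tamely on $f$. On every interval $[0,T]$ it is the only solution with $(\phi,\xi)\in C^\infty([0,T];V\times L^2(S))$ that vanishes at $t=0$.*

*Proof.* *Step 1: existence and bounds.* Choose increasing finite-dimensional subspaces of $H^1(\Omega)$ that contain $1$, have dense union, and on which the trace on $S$ is injective. They are obtained by slightly perturbing a dense sequence. We seek $\phi$ in such a subspace, put
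$$\xi=a^{-1}(f_1-\phi_t),\qquad\tilde v=f_2-\langle h,\phi_t\rangle,$$
and impose the first equation for $\chi$ in the subspace. This is a linear second-order differential system with positive definite mass matrix. We solve it with zero initial data. Taking $\chi=1$ gives $\int_S\xi=0$.

Put $\Xi=(\nabla\phi,\xi)\in L^2(\Omega)^2\times L^2(S)$ and $Q=\operatorname{diag}(A,a)$. Differentiate the equations $n$ times and take $\chi=\partial_t^{n+1}\phi$. With $c=[\partial_t^n,Q]\Xi-(0,\partial_t^nf_1)$ we get
$$\langle Q\partial_t^n\Xi+c,\ \partial_t^{n+1}\Xi\rangle=\partial_t^n\tilde v\,(\partial_t^nf_2-\partial_t^n\tilde v)\le\tfrac14|\partial_t^nf_2|^2.$$
Hence $\Theta=\partial_t^n\Xi+Q^{-1}c$ satisfies
$$\frac d{dt}\langle Q\Theta,\Theta\rangle\le|\partial_t^nf_2|^2+C\|Q_t\|\,\|\Theta\|^2+C\|\Theta\|\big(\|c\|+\|c_t\|\big).$$
Let $R_0=\|f\|_1$, and let $R_n=\|f\|_{n+1}+|\Xi|_{n-1}+\|Q_t\|_n|\Xi|_0$ for $n\ge1$. The only term of $c_t$ containing $\partial_t^n\Xi$ is $nQ_t\partial_t^n\Xi$. So (1.1) and $\|Q_t\|_1\le C$ give
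$$\|c(t)\|+\|c_t(t)\|\le C_n(1+t)^{-\rho}\big(\|\Theta(t)\|+R_n\big).$$
Gronwall's lemma yields $|\Xi|_n\le C_nR_n$. By induction,
$$|\Xi|_n\le C_n\big(\|f\|_{n+1}+\|Q_t\|_n\|f\|_1\big).\tag{6.8}$$
A weak-$*$ limit of these approximations solves (6.7) and satisfies (6.8). The computation with $n=0$ proves uniqueness.

*Step 2: decay.* As $t\to\infty$, $Q$ tends to $Q_\infty=\operatorname{diag}(A_{w_\infty},a_\infty)$, where $a_\infty=1/\partial_\alpha z_{\infty,1}$. Since $\rho\ge2$, we have $\|Q-Q_\infty\|_{n,1}\le C\|Q_t\|_n$.

Move the terms $(Q-Q_\infty)\Xi$ in (6.7) to the right side. The map $X_{w_\infty}$ is a diffeomorphism of $\Omega$ that fixes $\Gamma_0$. After composition with its inverse, the pair $(\phi,a_\infty\xi)$ solves the system in Proposition 5.3. Therefore, for each integer $\sigma\ge0$ and some $m_\sigma$,
$$\|\Xi\|_{n,\sigma+1}\le C_n\big(\|f\|_{n+m_\sigma,\sigma+1}+\|\Xi\|_{n+m_\sigma,\sigma}+\|Q_t\|_{n+m_\sigma}\|\Xi\|_{0,\sigma}\big).\tag{6.9}$$
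This holds for any solution with $\Xi\in\mathcal E_0^\sigma$ and $f\in\mathcal E_0^{\sigma+1}$, also when $f_0\ne0$. Starting from (6.8) and taking $\sigma=0,\dots,\rho-1$, we find that $f\mapsto(\Xi,\tilde v)$ is tame with values in $\mathcal E^\rho_0$.

*Step 3: regularity in space.* We have $\xi=a^{-1}(f_1-\phi_t+b(t))$, where the number $b(t)$ is fixed by $\int_S\xi=0$. Thus $\xi\in\mathcal E_0^\rho(H^{1/2}(S))$. Proposition 4.2(3), with $g=\xi_t$, gives $\phi\in\mathcal E_0^\rho(H^2(\Omega'))$. Since $H^2\subset W^{1,p}$, the formula for $\xi$ now gives $\xi\in\mathcal E_0^\rho(Y_1)$. A second application of Proposition 4.2(3) gives $\nabla\phi\in\mathcal E_0^\rho(\mathcal W_1)$. Each of these operations is tame. ∎

We next compute $\mathcal F'(q)$. A variation $\tilde q=(\tilde\eta,\tilde v)\in\mathcal E_0^\rho(\mathcal Q_2)$ produces variations $\tilde w,\tilde U$ in (6.2). They are determined by $\tilde w(0)=0$, by $\tilde U_2=\tilde\eta_t$ on $S$ modulo constants, and by
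$$d\overline{\tilde U}\wedge dX+d\overline U\wedge dE\tilde w=0,\qquad\tilde U\cdot\mathbf n=\tilde vh\ \text{ on }\Gamma_w,\qquad\tilde w_t=\tilde U\ \text{ on }S.\tag{6.10}$$
After an integration by parts in $\alpha$, we obtain $\mathcal F'(q)=\mathcal M+\mathcal K$, where
$$\mathcal M\tilde q=(G\cdot\tilde w,\ \tilde v),\qquad\mathcal K\tilde q=\Big(\partial_\alpha^{-1}(\tilde w_{tt}\cdot z_\alpha-z_{tt\alpha}\cdot\tilde w),\ \ell(\tilde U_t)\Big).\tag{6.11}$$
By Proposition 4.2 and (O), these formulas also make sense for $\tilde q\in\mathcal E_0^\rho(\mathcal Q_1)$. In that case $(\tilde w,\tilde U)\in\mathcal E_0^0(Z_1)\times\mathcal E_0^\rho(\mathcal W_1)$ depends tamely on $\tilde q$. In particular, $\mathcal K$ gains one derivative in space:
$$\mathcal K:\mathcal E_0^\rho(\mathcal Q_1)\to\mathcal E_0^\rho(\mathcal Q_2)\quad\text{is tame.}\tag{6.12}$$

**Lemma 6.2.** *Let $(\tilde w,\tilde U,\tilde v)$ be a smooth function of $t$ with values in $Z_1\times\mathcal W_1\times\mathbb R$. Put $D=\tilde U-M\,E\tilde w$ and $\xi=\tilde w\cdot\nu$.*

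1. *The first two equations in (6.10) hold if and only if $D=(\nabla X)^{-T}\nabla\phi$, where $\phi\circ X^{-1}$ is harmonic and has normal derivative $\tilde vh$ on the wall.*

2. *If all of (6.10) holds, then $\xi_t=D\cdot\nu$ on $S$, and the first equation of (6.7) holds with $f_0=0$. The sum of the two expressions in (6.11) is*
$$\big(\phi_t+a\xi+\mathfrak e,\ \ \tilde v+\langle h,\phi_t\rangle\big),\qquad\mathfrak e=\Pi_\alpha\,\frac{\tilde w\cdot z_\alpha}{|z_\alpha|^2}.\tag{6.13}$$

*Proof.* Write $\overline U=F\circ X$ with $F$ holomorphic. Then $\overline{M\,E\tilde w}=(F'\circ X)E\tilde w$, so
$$d\overline D\wedge dX=d\overline{\tilde U}\wedge dX-(F'\circ X)\,dE\tilde w\wedge dX=d\overline{\tilde U}\wedge dX+d\overline U\wedge dE\tilde w.$$
Differentiating $U\cdot\mathbf n=0$ along the straight parts of the wall shows that $M$ maps tangent vectors to tangent vectors there. So $D\cdot\mathbf n=\tilde U\cdot\mathbf n$ on $\Gamma_w$, which proves 1.

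On $S$ we have $\tilde w_t=D+M\tilde w$ and $z_{t\alpha}=Mz_\alpha$. Since $M$ is symmetric and traceless, $\nu_t=-M\nu$. Consequently
$$\xi_t=D\cdot\nu,\qquad\tilde w_t\cdot z_\alpha-z_{t\alpha}\cdot\tilde w=D\cdot z_\alpha=\phi_\alpha.$$
The first identity and Green's formula in $\Omega_w$ give the first equation of (6.7). Differentiating the second in time shows that the first component of $\mathcal K\tilde q$ is $\phi_t$. Finally, $G=a\nu+\Pi_\alpha z_\alpha/|z_\alpha|^2$ and $\ell(\tilde U)=\langle h,\phi\rangle$. This gives (6.13). ∎

Proposition 6.1 provides one space derivative fewer than the nonlinear problem requires. The error $\mathfrak e$ has the same defect. Both are repaired by (6.12).

**Proposition 6.3.** *There is a tame operator $\mathcal R(q)$ on $\mathcal E_0^\rho(\mathcal Q_2)$ such that*
$$\|\mathcal F'(q)\mathcal R(q)f-f\|_0\le C\|\mathcal F(q)\|_m\|f\|_m.\tag{6.14}$$
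*It is causal: if $f=0$ on $[0,T]$, then $\mathcal R(q)f=0$ on $[0,T]$. If $\mathcal F(q)=0$, then $\mathcal R(q)\mathcal F'(q)=I$.*

*Proof.* We first show that $\mathcal M$ has a tame inverse on $\mathcal E_0^\rho(\mathcal Q_j)$ for $j=1,2$. Put $b=G-e_2$, which is a small decaying coefficient with values in $W^{2-1/p,p}$. The equation $\mathcal M\tilde q=(g_1,g_2)$ means that $\tilde v=g_2$ and $\tilde\eta=g_1-b\cdot\tilde w$. It is therefore equivalent to
$$\tilde w_t=\Big(\mathcal U(w)\big(\partial_tg_1-b_t\cdot\tilde w-b\cdot\tilde w_t,\ g_2\big)+\mathcal U'(w)[\tilde w](\eta_t,v)\Big)\Big|_S,\qquad\tilde w(0)=0.$$
Since $b$ is small, we can solve for $\tilde w_t$. The result is an equation of type (O) in $Z_j$, which proves the claim. By uniqueness, the two inverses agree on $\mathcal E_0^\rho(\mathcal Q_2)$.

Given $f\in\mathcal E_0^\rho(\mathcal Q_2)$, let $(\phi,\xi,\tilde v)$ be the solution from Proposition 6.1, and put $D=(\nabla X)^{-T}\nabla\phi$. Then $D|_S$ takes values in $Z_1$, and multiplication by $M$ preserves $Z_1$. By (O), the equation
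$$\tilde w_t=D+M\tilde w,\qquad\tilde w(0)=0,$$
has a solution in $\mathcal E_0^0(Z_1)$, tame in $f$. By Lemma 6.2, $\tilde w$ and $\tilde U=D+M\,E\tilde w$ satisfy (6.10). Also $\tilde w\cdot\nu=\xi$, because both sides vanish at $t=0$ and have derivative $D\cdot\nu$. Hence
$$\tilde w_2=\frac{\xi+\tilde w_1\eta_\alpha}{\partial_\alpha z_1}\in\mathcal E_0^\rho(Y_1).$$
Thus $\hat q=(\tilde w_2,\tilde v)\in\mathcal E_0^\rho(\mathcal Q_1)$ is tame in $f$, and the variations it produces are $\tilde w$ and $\tilde U$. By (6.13),
$$(\mathcal M+\mathcal K)\hat q=f+(\mathfrak e,0).$$

We define
$$\mathcal R(q)f=\mathcal M^{-1}(f-\mathcal K\hat q)=\hat q-\mathcal M^{-1}(\mathfrak e,0).$$
The first expression and (6.12) show that $\mathcal R(q)$ is tame on $\mathcal E_0^\rho(\mathcal Q_2)$. The second gives
$$\mathcal F'(q)\mathcal R(q)f-f=-\mathcal K\mathcal M^{-1}(\mathfrak e,0).$$
Since $\mathfrak e\in\mathcal E_0^\rho(Y_1)$ is bilinear in $\Pi$ and $\tilde w$, (6.12) yields (6.14). Each step of the construction is causal.

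Finally, let $\mathcal F(q)=0$ and $f=\mathcal F'(q)\tilde q$. Then $\mathfrak e=0$. The functions $\phi,\xi,\tilde v$ associated with $\tilde q$ by Lemma 6.2 solve (6.7). By uniqueness, the construction above returns $\hat q=\tilde q$. ∎

## 7. Proof of the main results

*Proof of Theorem 3.2.* *Existence and estimate (3.2).* We now keep $m$ and $\delta$ fixed. Write $\varepsilon=\varepsilon_{n_0}$, where $n_0$ will be chosen below. We may assume that $\varepsilon>0$, since otherwise the rest state is a solution.

Borel's lemma gives a compactly supported smooth $q_0$ whose Taylor coefficients at $0$ are $(w_2^{(j)},v^{(j)})$. By cutting off the terms of order $j>n_0$ close enough to $t=0$, we arrange that $\|q_0\|_{n_0}\le C\varepsilon$. Let $q\in q_0+\mathcal E_0^\rho(\mathcal Q_2)$ satisfy (6.1). By induction and the uniqueness in Proposition 4.2(1), the solution of (6.2) has the Taylor coefficients $w^{(j)},U^{(j)}$. Compatibility therefore gives $\mathcal F(q)\in\mathcal E_0^\rho(\mathcal Q_2)$.

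Choose $\beta\in C_c^\infty(0,1)$ with integral $1$. For $\Lambda\ge1$ put $J_\Lambda f(t)=\int\beta(\tau)f(t-\tau/\Lambda)\,d\tau$. This operator preserves $\mathcal E_0^\rho$, and
$$\|J_\Lambda f\|_{n+i}\le C_{n,i}\Lambda^i\|f\|_n,\qquad\|f-J_\Lambda f\|_n\le C_n\Lambda^{-1}\|f\|_{n+1}.$$
By (6.5), $\|\mathcal F(q_0)\|_0\le C_*\varepsilon$. Set $\Lambda_0=(C_*\varepsilon)^{-1}$, which we may assume is at least $2$. Let $\Lambda_{j+1}=\Lambda_j^{3/2}$, and define
$$g_j=\mathcal F(q_j),\qquad r_j=\mathcal R(q_j)g_j,\qquad q_{j+1}=q_j-J_{\Lambda_j}r_j.$$
We prove by induction that
$$\|q_j\|_{2m}\le\delta/2,\qquad\|g_j\|_0\le\Lambda_j^{-1}.\tag{7.1}$$
Each constant below is independent of $j$, and depends on bounds for only finitely many of the numbers $\varepsilon_n$ and $\|q_0\|_n$.

Assume (7.1) up to the index $j$. For $i\le j$, tameness and (6.5) give
$$\|r_i\|_n\le C_n\big(\|q_i\|_{n+2m}+\varepsilon_{n+2m}\big).\tag{7.2}$$
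So $1+\|q_{i+1}\|_n\le C_n\Lambda_i^{2m}(1+\|q_i\|_n)$ for $n\ge2m$. We have $\prod_{i<j}\Lambda_i\le\Lambda_j^2$, and $C_n^j/\Lambda_j$ is bounded in $j$. It follows that
$$\|q_j\|_n+\|g_j\|_n+\|r_j\|_n\le C_n\Lambda_j^{5m}\qquad\forall\,n.\tag{7.3}$$

The exponent in (7.3) does not depend on $n$. Interpolating between (7.1) and (7.3), the latter taken at a sufficiently high order, gives $\|g_j\|_n\le C_n\Lambda_j^{-9/10}$ for every $n$. Tameness then gives $\|r_j\|_0\le C\Lambda_j^{-9/10}$. A second interpolation yields
$$\|r_j\|_n\le C_n\Lambda_j^{-4/5}\qquad\forall\,n.\tag{7.4}$$
Using (7.2) for $r_0$ and (7.4) for the later corrections, we obtain
$$\|q_{j+1}\|_n\le C_n\big(\|q_0\|_{n+2m}+\varepsilon_{n+2m}+\Lambda_0^{-6/5}\big).\tag{7.5}$$
For small $\varepsilon$ this gives the first inequality in (7.1) at the index $j+1$. Next, (6.5), (6.6) and (6.14) give
$$\|g_{j+1}\|_0\le C\big(\|r_j\|_m^2+\Lambda_j^{-1}\|r_j\|_{m+1}+\|g_j\|_m^2\big)\le C\Lambda_j^{-8/5}.$$
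This is at most $\Lambda_{j+1}^{-1}$ if $\Lambda_0$ is large.

The induction step, together with (7.5) for $n\le2m+\rho+1$, involves only finitely many norms of the data and of $q_0$. Choose $n_0$ larger than all their orders, and then choose $\varepsilon_*$ small. The induction closes.

By (7.4), $q_j$ converges in every norm to some $q\in q_0+\mathcal E_0^\rho(\mathcal Q_2)$, and $\mathcal F(q)=0$. Through (6.2) this defines a global solution with the given data. Estimate (3.2) follows from (7.5), (6.3) and (6.4).

*Uniqueness.* Any other solution with the same data arises through (6.2) from its own pair $q'=(w_2',v')$. Suppose that $r=q'-q$ is not identically zero, and let $T_0$ be the infimum of its support. Then $r$ vanishes to infinite order at $T_0$. If $T_0=0$, this follows from Remark 2.4.

Take $T>T_0$ close to $T_0$, and extend $r|_{[0,T]}$ by zero to negative times. Seeley's extension operator [22], which is bounded on every $C^n$, and a cutoff give an extension $r_T\in\mathcal E_0^\rho$ with $\|r_T\|_n\le C_n\|r\|_{C^n[0,T]}$, uniformly in $T$. These norms tend to zero as $T\downarrow T_0$.

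Put $f=\mathcal F(q+r_T)-\mathcal F'(q)r_T$. On $[0,T]$ we have $\mathcal F(q+r_T)=0$. By Proposition 6.3, $r=-\mathcal R(q)f$ there. Now (6.6) and (1.1) give
$$\|r_T\|_0\le C\|f\|_m\le C\|r_T\|_{2m}^2\le C\|r_T\|_0\|r_T\|_{4m}.$$
So $r_T=0$ for $T$ close to $T_0$, a contradiction.

*Rapid decay.* Suppose that $P$ and $v_e$ vanish for $t\ge T$. The triple $(w_t,U_t,v_t)$ satisfies (6.10). Let $D,\phi,\xi$ be associated with it by Lemma 6.2. Conservation of area gives $\int_S\xi=0$. Differentiating $\mathcal F(q)=0$ in time shows that $(\phi,\xi,v_t)$ solves the homogeneous system (6.7) for $t\ge T$.

Multiply this solution by a cutoff that vanishes for $t\le T$ and equals $1$ for $t\ge T+1$. We get a solution of (6.7) in $\mathcal E_0^0$ with compactly supported $f_0,f_1,f_2$. By (6.9) and Step 3 in the proof of Proposition 6.1, $D\in\mathcal E^\sigma(\mathcal W_1)$ for every $\sigma$.

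For $t\ge T$ we have
$$z_{tt}=D+Mz_t,\qquad\eta_\alpha=-z_{tt}\cdot z_\alpha,\qquad v=-\langle h,\phi\rangle.$$
If $q\in\mathcal E^\sigma(\mathcal Q_2)$, then $U$, $M$ and $z_t$ belong to $\mathcal E^\sigma$ by (6.2). The three identities then give $q\in\mathcal E^{2\sigma}(\mathcal Q_2)$. Starting from $\sigma=\rho$, we conclude that $q$ and $U$ belong to every $\mathcal E^\sigma$. Together with (6.4), this proves the third assertion. ∎

*Proof of Proposition 3.3.* 1. A harmonic function that is constant on $\Gamma_0$ and has zero normal derivative there is constant in $\Omega$, by reflection and analytic continuation. So no $\varphi_k$ is constant on $\Gamma_0$. Hence each $h\mapsto\langle h,\varphi_k\rangle$ is a nonzero bounded functional on the space of profiles.

Let $\beta$ and $\kappa$ be as in (5.7). Define $W\in H^1_{top}$ by $(W,\chi)_V=\int_\Omega\kappa\chi$ for all $\chi\in H^1_{top}$. Then $\frac\pi2\gamma(h)=\langle h,W\rangle$. The function $W+\beta r^{-\mu}\cos\mu\theta$ is harmonic. It is not constant, because it is not in $H^1$. It equals $W$ on $\Gamma_0$ and has zero normal derivative there. So $W$ is not constant on $\Gamma_0$, and $\gamma$ is a nonzero bounded functional.

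When the eigenvalues are simple, the nondegenerate profiles are exactly those outside the kernels of these countably many functionals. Baire's theorem gives the density.

2. Put $c=\cot\omega$, and allow $c$ to range over $(-\infty,\pi)$. The map (4.1) sends $(0,\pi)\times(-1,0)$ onto the trapezoid and fixes $S$. The transported Dirichlet form depends analytically on $c$. So does its minimum over all extensions of a given trace, which is a closed form in $L^2(S)$ with the fixed domain $H^{1/2}(S)$.

The associated Dirichlet to Neumann operators thus form a self-adjoint holomorphic family of type (B) with compact resolvent. By the Rellich–Kato theorem [10, Theorem VII.3.9 and Remark VII.4.22], see also [11], the eigenvalues of such a family, counted with multiplicity, are given by real analytic functions on the whole parameter interval. At $c=0$ they are the distinct numbers $k\tanh k$, $k\ge0$. Any two of these functions therefore agree only on a countable set. ∎
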